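\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{quest}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\GL}{GL}
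\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}

\title{Integral points on odd degree hyperelliptic curves: $2$-descent, Pad\'e approximation and a density zero theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}\textit{Keywords:} hyperelliptic curve, integral point, $2$-descent, Pad\'e approximation, determinant method\end{small}

\begin{small}\textit{MSC classes:} 11G30, 11D45 (Primary); 11J68, 14G05 (Secondary)\end{small}

\paragraph{Abstract} Fix a genus $g\geq 2$ and a finite set $\cS$ of primes. We prove that $100\%$ of the curves $y^2=x^{2g+1}+c_2x^{2g-1}+\dots+c_{2g+1}$ with integer coefficients, ordered by height, have no $\cS$-integral point. By $2$-descent, such a point gives an unusually good rational approximation to an algebraic direction which moves with the curve. We show that these approximations cannot exist for many neighbouring parameters at once. As a consequence, the integral Hasse principle fails for almost all locally soluble curves in the family.

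\section{Introduction}

Siegel proved in 1929 that an equation $y^2=f(x)$, with $f\in\Z[x]$ separable of degree at least $3$, has finitely many integer solutions \cite{Sie}, and Baker later bounded their size \cite{Bak}. Neither result tells us how often a solution exists. We study this problem for the standard family of hyperelliptic curves with a rational Weierstrass point.

Let us first say how these curves are counted. Fix $g\geq 2$, and set $n:=2g+1$ and $w:=2+3+\dots+n$. The \emph{height} of
$$f(x)=x^n+c_2x^{n-2}+\dots+c_n$$
is $\hgt(f):=\max_k|c_k|^{1/k}$. Let $\cP(H)$ be the set of separable such $f$ with integer coefficients and height at most $H$, so that $\#\cP(H)\sim 2^{n-1}H^w$. It is expected that for $100\%$ of these $f$, the only rational point of the curve $y^2=f(x)$ is the point at infinity (see \cite{PS}, and \cite{PV} for the analogous conjecture on hypersurfaces). For integral points, this leads to the following question.

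\begin{quest}\label{quest}
For fixed $g$, does the proportion of $f\in\cP(H)$ such that $y^2=f(x)$ has a solution in integers tend to $0$ as $H\to\infty$\,?
\end{quest}

The closest results we know of are the following:
\begin{itemize}
\item Bhargava and Gross proved that the $2$-Selmer group of the Jacobian has average size $3$. With Chabauty's method, they deduced that a positive proportion of the curves have at most three rational points \cite{BG};
\item Poonen and Stoll proved that the curves with no affine rational point have positive lower density when $g\geq 3$, and lower density at least $1-(12g+20)2^{-g}$ in general \cite{PS};
\item for $g=2$, Alp\"oge proved that the average number of rational points is bounded \cite{Alp}.
\end{itemize}
None of these gives density $1$ in a fixed genus, even for integral points. Small solutions are easy to count, and the difficulty is to exclude the possibility that a positive proportion of the curves each carry one very large solution. Faye \cite{Faye} discusses the same difficulty for Thue equations.

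We answer Question~\ref{quest} in every genus $g\geq2$, and we allow denominators at finitely many primes.

\begin{theo}\label{main}
Let $g\geq 2$, let $\cS$ be a finite set of primes, and let $\Z_\cS$ be the ring of $\cS$-integers. The number of $f\in\cP(H)$ such that $y^2=f(x)$ has a solution $(x,y)\in\Z_\cS^2$ is $o(H^w)$ as $H\to\infty$.
\end{theo}

\begin{cor}\label{hasse}
The $f$ such that $y^2=f(x)$ is soluble in $\R$ and in every $\Z_\ell$ have positive lower density, and for $100\%$ of them the equation has no solution in $\Z$.
\end{cor}

In \cite{BG} and \cite{PS}, one keeps only those $f$ for which no prime $\ell$ satisfies $\ell^{2k}\mid c_k$ for all $k$. They form a positive proportion of $\cP(H)$, so Theorem~\ref{main} also holds with that convention. Our proof gives no rate of convergence. It needs $\cS$ to be fixed, and it does not settle the problem for all rational points.

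The starting point is the $2$-descent map $(x,y)\mapsto x-\theta$, where $\theta$ is a root of $f$ \cite{Sch}. Using the orbits of Bhargava and Gross, we lift each point to a covering curve indexed by a lattice point $a$ in a box (Section~\ref{secdescent}). The lift is an integer vector which lies very close to a line, and this line is an algebraic function of $a$ (Section~\ref{seclocal}). Corvaja and Zannier deduce Siegel's theorem from approximations of this kind by the Subspace Theorem \cite{CZ}. In our setting the field of definition of the line varies with $a$, so the version with moving targets of Ru and Vojta \cite{RV} does not apply.

We compare neighbouring values of $a$ instead. For large solutions (Section~\ref{seclarge}), we take $m$ neighbours and construct a Pad\'e approximation which is multilinear in their $m$ lifts. The $m$ lines may generate a field whose degree is exponential in $m$, but their Taylor coefficients at a common base point lie in a field of bounded degree. This is what makes the construction possible. We borrow the Pad\'e construction from Siegel's method for $G$-functions \cite{Sie,Bom,Chu}, the use of many approximations and of the law of large numbers from Roth \cite{Roth} and Faltings--W\"ustholz \cite{FW}, and the Wronskian argument from Shidlovskii \cite{Shi}. Solutions of polynomial size are treated in Section~\ref{secmedium} by the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. We conclude in Section~\ref{secend}.

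\paragraph{Notations.} We set $\Sigma:=\cS\cup\{\infty\}$. For $v\in\Sigma$, the field $\CC_v$ is the completed algebraic closure of $\Q_v$, with its usual absolute value $|\cdot|_v$, and $\|\cdot\|_v$ is the maximum norm on vectors and matrices. The \emph{length} of an integer polynomial is the sum of the absolute values of its coefficients. The degree or length of a matrix of polynomials is the maximum over its entries. We write $\partial_k:=\partial/\partial a_k$, and use multi-indices in the usual way. Intervals of integers are written $\llbracket\cdot,\cdot\rrbracket$.

\section{$2$-descent and integral orbits}\label{secdescent}

\subsection{Two families of coverings}

Endow $\Z^n$ with the symmetric bilinear form $\langle\cdot,\cdot\rangle$ whose Gram matrix has ones on the antidiagonal and zeros elsewhere. Its signature is $(g+1,g)$. Its special orthogonal group $G$ acts by conjugation on the space $V$ of self-adjoint matrices of trace $0$, which has dimension $w$.

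\begin{defi}
We consider two families of $n\times n$ matrices $\Theta_a$, with entries in $\Z[a_1,\dots,a_N]$.
\begin{itemize}
\item In \emph{Family I}, $N=w$ and $\Theta_a$ is the element of $V$ with coordinates $a$ in a fixed basis of $V(\Z)$. Each $a_k$ has weight $w_k=1$.
\item In \emph{Family II}, $N=n-1$, $a=(c_2,\dots,c_n)$, and $\Theta_a$ is the companion matrix of $f$, with eigenvector $e(\theta):=(1,\theta,\dots,\theta^{n-1})^t$ for each root $\theta$. Here $a_k=c_{k+1}$ has weight $w_k=k+1$.
\end{itemize}
Let $f_a$ be the characteristic polynomial of $\Theta_a$, let $\Delta(a)$ be its discriminant, and let $U:=\{\Delta\neq0\}\subset\mathbb{A}^N_\Q$. An \emph{eigenbasis} at $a\in U$ is an invertible matrix $E$ whose columns satisfy $\Theta_ae_j=\theta_je_j$ and are normalized by
$$\langle e_j,e_j\rangle=1/f_a'(\theta_j)\quad\text{in Family I},\qquad e_j=\pm e(\theta_j)\quad\text{in Family II}.$$
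\end{defi}

In both families $\sum w_k=w$, and $\Delta$ is weighted homogeneous of degree $n(n-1)$. Over an algebraically closed field, eigenbases exist and are unique up to signed permutations of the columns. To an eigenbasis we attach the vector $u$ and the matrix $K$ given by
$$u:=e_1+\dots+e_n,\qquad K:=\big(u\mid\Theta_au\mid\dots\mid\Theta_a^{n-1}u\big).$$
Since $K$ is the product of $E$ and the Vandermonde matrix of the $\theta_j$, we have
\begin{equation}\label{detK}
(\det K)^2=\pm1\quad\text{in Family I},\qquad \det K=\pm\Delta(a)\quad\text{in Family II}.
\end{equation}

\begin{defi}
A \emph{frame} of rank $r$ is a closed $\Q$-subvariety $\cF\subset U\times\GL_r$ which is a torsor over $U$ under a finite group $\Gamma\subset\GL_r(\Q)$ acting by right multiplication. Its fibre over $a$ is denoted by $\cF_a$. It is \emph{irreducible} if the monodromy group $\Gamma_0\subseteq\Gamma$ of the covering $\cF(\CC)\to U(\CC)$ acts irreducibly on $\CC^r$.
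\end{defi}

In each family, the eigenbases form a frame of rank $n$. In Family II we need a second frame. Consider the linear map
$$\pi_a\colon(\xi_0,\dots,\xi_{n-1})\longmapsto\big(n\xi_i-\Tr(\Theta_a^i)\,\xi_0\big)_{1\leq i\leq n-1},$$
whose kernel is spanned by $\sum_je(\theta_j)$. The matrices with columns $\pi_ae(\theta_1),\dots,\pi_ae(\theta_{n-1})$, for all orderings of the roots, form a frame of rank $n-1$ with group $S_n$. We call it the \emph{reduced frame}.

\begin{lem}\label{monodromy}
In Family I, the frame of eigenbases is irreducible, and its monodromy group contains all changes of an even number of signs. In Family II, the reduced frame is irreducible.
\end{lem}

\begin{proof}
In Family I, an even sign change of the $e_j$ is induced by an element of $G(\CC)$ commuting with $\Theta_a$. Join it to the identity by a path $\gamma_t$ in the connected group $G(\CC)$. Along the loop $\gamma_t\Theta_a\gamma_t^{-1}$, the eigenbasis $E$ continues as $\gamma_tE$, so this sign change belongs to $\Gamma_0$. Next, keep the eigenlines fixed and move the eigenvalues, distinct and with sum $0$, to any permutation of themselves. The endpoint is $G(\CC)$-conjugate to $\Theta_a$, so the path can be closed up inside that orbit. Hence $\Gamma_0$ surjects onto $S_n$. The coordinate axes carry distinct characters of the group of even sign changes and are permuted transitively, which proves irreducibility.

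In Family II, the monodromy of the reduced frame is the standard representation of $S_n$.
\end{proof}

For $a\in U(\CC)$, define the curve
$$\cD_a:=\Big\{\sum_jZ_je_j\ \Big|\ Z_1^2+\theta_1=\dots=Z_n^2+\theta_n\Big\}\subset\CC^n.$$
It does not depend on the eigenbasis, and the union of the $\cD_a$ is a closed $\Q$-subvariety $\cD$ of $U\times\mathbb{A}^n$. Calling $x$ the common value of the $Z_j^2+\theta_j$, we see that $\cD_a$ is obtained from the $x$-line by adjoining the square roots of the $x-\theta_j$. These are independent modulo squares, so $\cD_a$ is irreducible. Being stable under all sign changes of the $Z_j$, it spans $\CC^n$.

\begin{lem}\label{nosection}
In either family, there is no polynomial map $\xi\colon\CC^N\to\CC^n$ with $\xi(a)\in\cD_a$ for all $a\in U(\CC)$.
\end{lem}

\begin{proof}
Recall Euler's formula: $\sum_j\theta_j^i/f_a'(\theta_j)$ equals $0$ for $0\leq i\leq n-2$, and $1$ for $i=n-1$. In Family I it gives $\langle\xi,\Theta_a^{n-2}\xi\rangle=-1$ on $\cD_a$. For a polynomial map this identity would also hold at $a=0$, which is absurd.

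In Family II, regard $a$ as a function of the roots, on the hyperplane $\sum\theta_j=0$, and write $\xi(a)=\sum Z_je(\theta_j)$. Inverting the Vandermonde matrix shows that $f_a'(\theta_j)Z_j$ is a polynomial. So for every $j$, the function $x=Z_j^2+\theta_j$ has poles only along hyperplanes $\theta_j=\theta_k$. As $n\geq3$, it has no pole, hence $x$ and the $Z_j$ are polynomials. In the identity $(Z_1-Z_2)(Z_1+Z_2)=\theta_2-\theta_1$, one factor must be constant. Thus $Z_1$ is a nonconstant affine function of $\theta_2-\theta_1$. It is likewise one of $\theta_3-\theta_1$, a contradiction.
\end{proof}

\subsection{Lifting rational points}

Since $f$ is monic of odd degree, the abscissa of a rational point of $y^2=f(x)$ has the form $p/q^2$, with $p,q$ coprime integers and $q\geq1$.

\begin{defi}
Let $a\in\Z^N$ with $\Delta(a)\neq0$. A \emph{lift of $p/q^2$ at $a$} is a vector $\xi\in\Z^n$ such that, in one and hence every eigenbasis over $\overline{\Q}$,
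$$\xi=\sum_jZ_je_j\qquad\text{with}\qquad Z_j^2=p-q^2\theta_j.$$
In particular $\xi/q\in\cD_a$. We call $\xi$ an \emph{$\cS$-lift} if all prime factors of $q$ lie in $\cS$. In Family I, we say that $\Theta_a$ is \emph{distinguished} if $u\in\Q^n$ for some eigenbasis.
\end{defi}

\begin{rem}
Let $L:=\Q[\theta]=\Q[z]/(f_a)$. Then $\Theta_a$ is distinguished exactly when there is an isometry from $L$, with the form $\Tr(\beta\beta'/f_a'(\theta))$, to $\Q^n$ which carries multiplication by $\theta$ to $\Theta_a$; the vector $u$ is the image of $1$. This is the distinguished orbit of \cite{BG}.
\end{rem}

The next construction is a special case of the one in \cite[\S8]{BG}. We give the proof because we need to keep track of the vector $\xi$.

\begin{prop}\label{lift}
Let $f\in\cP(H)$ be irreducible, and let $p/q^2$ be the abscissa of a rational point of $y^2=f(x)$. Then $p/q^2$ has a lift at some $a\in\Z^N$ with $f_a=f$, either in Family II, or in Family I with $\Theta_a$ not distinguished.
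\end{prop}

\begin{proof}
Let $L:=\Q[\theta]=\Q[z]/(f)$ and $\alpha:=p-q^2\theta$. The norm of $\alpha$ is $q^{2n}f(p/q^2)=b^2$ for some integer $b>0$. If $\alpha=Z^2$ with $Z\in L$, then $Z$ is an algebraic integer, and $(\Tr(Z\theta^i))_{0\leq i<n}$ is a lift in Family II.

Suppose that $\alpha$ is not a square. The integer $q$ is invertible in $\Z[\theta]/(\alpha)$, and $\theta=p/q^2$ there, so this ring is $\Z/b^2\Z$. Therefore the ideal $\mathfrak{a}:=(b,\alpha)$ has index $b$ in $\Z[\theta]$, and $\mathfrak{a}^2\subseteq(\alpha)$. By Euler's formula, the form
$$(\beta,\beta')\longmapsto\Tr\left(\frac{\beta\beta'}{\alpha f'(\theta)}\right)$$
is integral on $\mathfrak{a}$, has determinant $(-1)^g$, and vanishes on the span of $\alpha,\alpha\theta,\dots,\alpha\theta^{g-1}$. Its signature is thus $(g+1,g)$. An indefinite unimodular lattice of odd rank is determined by its signature \cite[Chapter~V]{SerCA}, so we may identify $\mathfrak{a}$ isometrically with $\Z^n$. Multiplication by $\theta$ becomes a matrix $\Theta_a\in V(\Z)$.

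If $\iota_j$ are the primitive idempotents of $L\otimes\overline{\Q}$, the eigenbases are given by $e_j=Z_j\iota_j$ with $Z_j^2=p-q^2\theta_j$. So $\xi:=\alpha=\sum Z_je_j$ is a lift. Finally $u^2=\alpha$ for every eigenbasis, hence $u\notin L$ and $\Theta_a$ is not distinguished.
\end{proof}

\subsection{Counting orbits}

Let $\mathcal{O}(H)$ be the set of $G(\Z)$-orbits of non-distinguished elements of $V(\Z)$ whose characteristic polynomial is irreducible and has height at most $H$. We use the upper bound contained in the asymptotic formula of Bhargava and Gross.

\begin{theo}[{\cite[\S10]{BG}}]\label{BG}
Normalize volumes so that $V(\Z)$ has covolume $1$. A fundamental domain for $G(\Z)$ acting on $\{a\in U(\R)\mid\hgt(f_a)<1\}$ has finite volume $\mathcal{V}$, and $\#\mathcal{O}(H)\leq(\mathcal{V}+o(1))H^w$.
\end{theo}

\begin{cor}\label{tight}
For every $\varepsilon>0$ there is $\kappa>0$ such that, for large $H$, all but at most $\varepsilon H^w$ orbits in $\mathcal{O}(H)$ contain a matrix $\Theta_a$ with $\|a\|_\infty\leq H/\kappa$.
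\end{cor}

\begin{proof}
An element of $G$ conjugating $\Theta_a$ to $\Theta_{a'}$ has the form $E'E^{-1}$, with $E,E'$ eigenbases at $a,a'$. Hence $G(\Z)$ acts properly discontinuously on $U(\R)$. It acts faithfully on $V$, so it acts freely outside a closed null set. We can therefore find a finite union $\Omega$ of closed cubes in the region of Theorem~\ref{BG}, of volume at least $\mathcal{V}-\varepsilon/2$, whose points are pairwise inequivalent. The set $H\Omega$ contains $(\operatorname{vol}\Omega+o(1))H^w$ integer points, again pairwise inequivalent.

By Lemma~\ref{monodromy}, the monodromy is transitive on the roots and fixes none of the vectors $u$. By Hilbert's Irreducibility Theorem \cite[\S3.4]{SerTG}, only $o(H^w)$ of these points are distinguished or have reducible characteristic polynomial. Comparing with Theorem~\ref{BG} gives the result.
\end{proof}

\section{Local study of the lifts}\label{seclocal}

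In Sections~\ref{seclocal} to~\ref{secmedium}, we fix one of the two families and a real number $\kappa\in(0,1)$, and we take $H$ large. The letter $C$ denotes a positive constant which may change from line to line. It may depend on $g$, $\cS$, $\kappa$ and the fixed data of the statement being proved, but not on $H$ or $a$. The same holds for implied constants.

\begin{defi}\label{good}
A parameter $a\in\Z^N$ is \emph{good} if
$$|a_k|\leq(H/\kappa)^{w_k}\ \text{ for all }k,\qquad|\Delta(a)|\geq\kappa H^{n(n-1)},\qquad|\Delta(a)|_\ell\geq\kappa\ \text{ for all }\ell\in\cS.$$
The \emph{size} of $p/q^2$, or of a lift of $p/q^2$, is $Y:=\max(|p|,Hq^2)$.
\end{defi}

We want to move $a$ by steps which are small at all places of $\Sigma$ together. Set
$$\sigma:=\frac1{8\#\Sigma},\qquad\rho:=H^\sigma,\qquad M:=\prod_{\ell\in\cS}\ell^{k_\ell}\quad\text{where }H^{2\sigma}\leq\ell^{k_\ell}<\ell H^{2\sigma}.$$
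Then $M\rho\leq H^{1/2}$. A frame is finite \'etale over $U$, so a regular function on it has a Taylor expansion in the coordinates $a$ at each of its points.

\begin{lem}\label{taylor}
Let $\varphi$ be a regular function on a frame $\cF$. Let $a$ be good, $v\in\Sigma$ and $E\in\cF_a(\CC_v)$. The Taylor series $\varphi(a+Mh)=\sum_\nu\varphi_\nu h^\nu$ at $E$ satisfies
$$|\varphi_\nu|_v\leq H^C\rho^{-|\nu|}.$$
If $\|h\|_v<\rho$, its sum is the value of $\varphi$ at a point $E(a+Mh)\in\cF_{a+Mh}(\CC_v)$ which does not depend on $\varphi$.
\end{lem}

\begin{proof}
Let $v=\infty$. On the complex polydisc of centre $a$ and radius $H^{1/2}$, the polynomial $\Delta$ varies by $O(H^{n(n-1)-1/2})$, so $|\Delta|\geq1$ there. The covering splits over this polydisc. As $\varphi$ is integral over $\Q[a,1/\Delta]$, it is bounded by $H^C$ on each sheet, and Cauchy's inequalities give the estimate.

Let $v=\ell$. Let $\Lambda$ be the $\Z[a]$-module spanned by $\varphi$ and by finitely many generators of the $\Q[a,1/\Delta]$-module of regular functions. Choose a nonzero integer multiple $D$ of a power of $\Delta$ such that $D\partial_k\Lambda\subseteq\Lambda$ for all $k$. By induction, $D^{|\nu|}\partial^\nu\varphi\in\Lambda$. Elements of $\Lambda$ have uniformly bounded $\ell$-adic values above good parameters, and $|1/\nu!|_\ell\leq\ell^{|\nu|}$. Hence $|\varphi_\nu|_\ell\leq C(CH^{-2\sigma})^{|\nu|}$, which is enough.

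Applying the estimate to generators of the algebra of regular functions, we see that summing Taylor series at $h$ is a ring homomorphism from this algebra to $\CC_v$. This is the required point.
\end{proof}

For $0\leq i<n$, set $Y_{\infty,i}:=Y^{1/2}(q^2/Y)^i$, and $Y_{\ell,i}:=|q|_\ell^{2i}$ for $\ell\in\cS$. For an $\cS$-lift, the product formula gives
\begin{equation}\label{prodY}
\prod_{v\in\Sigma}Y_{v,i}=Y^{1/2-i}.
\end{equation}

\begin{lem}\label{approx}
Let $\xi$ be an $\cS$-lift at a good parameter $a$, and let $v\in\Sigma$. There is an eigenbasis over $\CC_v$ for which $\xi=K\cdot(y_0,\dots,y_{n-1})^t$ with $|y_i|_v\ll Y_{v,i}$ for all $i$.
\end{lem}

\begin{proof}
The $y_i$ are the coefficients of the polynomial of degree less than $n$ taking the value $Z_j$ at $\theta_j$. By changing the signs of the $e_j$, we may choose the square roots $Z_j$ freely. When the series converges, we take
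\begin{equation}\label{binomial}
Z_j=\sqrt p\,\sum_{k\geq0}\binom{1/2}{k}\left(-\frac{q^2}{p}\right)^k\theta_j^k.
\end{equation}
Then $y_i$ is obtained by replacing $\theta_j^k$ with the coefficient of $z^i$ in the remainder of $z^k$ modulo $f_a(z)$. This coefficient is an integer. It vanishes for $k<i$, and has absolute value at most $(CH)^{k-i}$ otherwise.

Let $v=\infty$. If $|p|/(Hq^2)$ exceeds a large enough constant, \eqref{binomial} gives $|y_i|\ll|p|^{1/2}|q^2/p|^i$, as required. Otherwise $Y\asymp Hq^2$. Since $a$ is good, $|\theta_j|\ll H$ and $|\theta_j-\theta_k|\gg H$ for $j\neq k$. Lagrange interpolation then gives $|y_i|\ll Y^{1/2}H^{-i}\asymp Y_{\infty,i}$.

Let $v=\ell$. The $\theta_j$ and $Z_j$ are integral and $|\Delta(a)|_\ell\geq\kappa$, so $|y_i|_\ell\ll1$. This suffices if $\ell^2\nmid q$. If $\ell^2\mid q$, then $p$ is a unit and $|q^2/4|_\ell<1$. As $4^k\binom{1/2}{k}\in\Z$, the series \eqref{binomial} converges and gives $|y_i|_\ell\leq|q^2/4|_\ell^i$.
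\end{proof}

\section{Large solutions and Pad\'e approximation}\label{seclarge}

\subsection{An approximation theorem for almost all parameters}

Let $\cF$ be a frame of rank $r$ with group $\Gamma$, and let $\cT\subset\Q^r\setminus\{0\}$ be finite. For $\xi\in\Z^r$, set
$$\dist_v(a,\xi):=\inf\big\{\|\xi-yEt\|_v\ \big|\ y\in\CC_v,\ E\in\cF_a(\CC_v),\ t\in\cT\big\}.$$

\begin{theo}\label{large}
Assume that $\cF$ is irreducible and $r\geq3$, and let $A\geq1$. There is a constant $A_0$ such that only $o(H^w)$ good parameters $a$ admit a nonzero $\xi\in\Z^r$, a real number $X\in[H^{A_0},\exp(H^A)]$ and numbers $\varepsilon_v\in(0,1]$ with
$$\|\xi\|_\infty\leq X,\quad\dist_\infty(a,\xi)\leq X\varepsilon_\infty,\quad\dist_\ell(a,\xi)\leq\varepsilon_\ell\ \ (\ell\in\cS),\quad\prod_{v\in\Sigma}\varepsilon_v\leq X^{-19/10}.$$
\end{theo}

The proof uses an integer $m$. Throughout it, \textbf{the constants $C$ do not depend on $m$}. We choose $m$ large in terms of these constants, then $A_0$ large in terms of $m$, and finally $H$ large in terms of both. Implied constants may depend on $m$.

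We first sort the solutions. Let $T$ be the smallest term of the sequence $\lceil1.001^k\rceil$ such that $X\leq H^T$. Then $H^T\leq X^{1.01}$. Let $\lambda_v$ be the largest multiple of $T/(20\#\Sigma)$ not exceeding $\min(2T,-\log_H\varepsilon_v)$. Since $1.9/1.01-1/20>9/5$, we have
\begin{equation}\label{window}
A_0\leq T\leq H^A,\qquad0\leq\lambda_v\leq2T,\qquad\sum_{v\in\Sigma}\lambda_v\geq\frac95T.
\end{equation}
There are $O(\log H)$ possibilities for $T$ and the $\lambda_v$, and we fix one. Put $X_\infty:=H^T$ and $X_\ell:=1$. Let $\cA$ be the set of good $a$ for which some nonzero $\xi\in\Z^r$ satisfies
\begin{equation}\label{defA}
\|\xi\|_v\leq X_v\quad\text{and}\quad\dist_v(a,\xi)\leq X_vH^{-\lambda_v}\qquad\text{for all }v\in\Sigma.
\end{equation}
It is enough to prove that $\#\cA\ll H^w(\log H)^{-2}$, uniformly in $T$ and the $\lambda_v$.

Set $B:=\lceil(\log H)^{2m}\rceil$. A tuple $(h_1,\dots,h_m)$ of elements of $\llbracket1,B\rrbracket^N$ is called \emph{generic} if the $m$ polynomials $\Delta(a+Mh_i)$ are pairwise coprime. The main step is the following.

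\begin{prop}\label{cluster}
For a generic tuple, the number of $a\in\Z^N$ such that $a+Mh_i\in\cA$ for all $i$ is $O(H^{w-1})$, uniformly in the tuple, in $T$ and in the $\lambda_v$.
\end{prop}

\subsection{The auxiliary multilinear form}

Fix a generic tuple. Fix also a connected component $\cF^0$ of $\cF$, with function field $\cK$. It surjects onto $U$, and $[\cK:\Q(a)]\leq\#\Gamma$.

Let $a$ be counted in Proposition~\ref{cluster}, and let $\xi_i$ satisfy \eqref{defA} at $a+Mh_i$. The parameter $a$ is good for the constant $\kappa/2$, so Lemma~\ref{taylor} applies to it. For each $v$, choose $E_v\in\cF^0_a(\CC_v)$. The fibre at $a+Mh_i$ is $E_v(a+Mh_i)\Gamma$. Hence $\dist_v(a+Mh_i,\xi_i)$ is the distance from $\xi_i$ to the line spanned by $E_v(a+Mh_i)t_{v,i}$, for some $t_{v,i}\in\Gamma\cT$. There are $O(1)$ possibilities for the collection $(t_{v,i})$. We fix one, and call the corresponding parameters $a$ \emph{centres}. Our task is to count the centres.

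Extend each $t\in\Gamma\cT$ to a basis $t^{(1)}=t,t^{(2)},\dots,t^{(r)}$ of $\Q^r$. Put $R:=r^m$. For $I\in\llbracket1,r\rrbracket^m$, set
$$t_{v,I}:=t_{v,1}^{(I_1)}\otimes\dots\otimes t_{v,m}^{(I_m)}\in\Q^R.$$
Call $I$ \emph{heavy} if more than $2m/5$ of its entries equal $1$. As $1/r\leq1/3$, Hoeffding's inequality shows that there are at most $Re^{-2m/225}$ heavy indices.

Let $E\in\GL_r(\cK)$ be the tautological matrix. Using Taylor series, we define
$$\cE:=E(a+sMh_1)\otimes\dots\otimes E(a+sMh_m)\in\GL_R(\cK[[s]]).$$
The matrices $(\partial_kE)E^{-1}$ are $\Gamma$-invariant, so they are regular on $U$. We fix a nonzero integer multiple $D$ of a power of $\Delta$ such that
\begin{equation}\label{ode}
D\,\partial_kE=\Omega_kE,\qquad\Omega_k\in\mathrm{M}_r(\Z[a]).
\end{equation}

\begin{lem}\label{pade}
Let $T':=4mT/\sigma$. There is a row vector $\Phi\in\Z[a,s]^R$, of degree at most $T$ in each variable and of length at most $H^{2T}$, such that $\Phi(a,1)$ is not identically zero and
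\begin{equation}\label{vanish}
\Phi\,\cE\,t_{v,I}\equiv0\pmod{s^{T'}}\qquad\text{for all }v\in\Sigma\text{ and all heavy }I.
\end{equation}
\end{lem}

\begin{proof}
Let $\delta_i$ be the derivative in the direction $Mh_i$. By \eqref{ode}, $D^j\delta_i^jE=P_{i,j}E$, where the matrices $P_{i,j}\in\mathrm{M}_r(\Z[a])$ satisfy
$$P_{i,j+1}=D\,\delta_iP_{i,j}-j(\delta_iD)P_{i,j}+P_{i,j}P_{i,1}.$$
So $P_{i,j}$ has degree at most $Cj$ and length at most $(CjH)^j$. By Leibniz's rule, the coefficient of $s^j$ in $\cE$ is $Q_jE^{\otimes m}/(j!D^j)$, where $Q_j\in\mathrm{M}_R(\Z[a])$ has degree at most $Cj$ and length at most $(CmjH)^j$.

Write $\Phi=\sum_k\Phi^{(k)}(a)s^k$. Condition \eqref{vanish} says that for all $j<T'$, all $v$ and all heavy $I$,
$$\Big(\sum_{k\leq j}\frac{j!}{(j-k)!}D^k\Phi^{(k)}Q_{j-k}\Big)\,E^{\otimes m}t_{v,I}=0.$$
The vector $E^{\otimes m}t_{v,I}$ has entries in $\cK$, whose degree is bounded independently of $m$. Expand it in a basis of $\cK$ over $\Q(a)$ and clear denominators. This replaces it by at most $\#\Gamma$ vectors in $\Z[a]^R$, whose degrees and lengths are bounded in terms of $m$. Since $T\geq A_0$, each triple $(j,v,I)$ gives at most $\#\Gamma$ polynomial identities in $a$, of degree at most $CmT$.

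The coefficients of $\Phi$ are $R(T+1)^{N+1}$ unknowns. They are subject to at most
$$C\,Re^{-2m/225}(mT)^{N+1}$$
homogeneous linear equations. As $T'\leq H^{A+1}$, the coefficients of these equations are integers of absolute value at most $H^{CmT}$. For $m$ large, there are at least $m^2$ times as many unknowns as equations. Siegel's lemma then gives a nonzero integer solution bounded by
$$\big(R(T+1)^{N+1}H^{CmT}\big)^{1/(m^2-1)}\leq H^T.$$

Finally, divide $\Phi$ by the largest power of $s-1$ dividing all its entries. This preserves \eqref{vanish}. The exponent is at most $T$, so expanding the inverse of this power in $\Z[[s]]$ shows that the resulting length is at most $(T+1)^{N+2}4^TH^T\leq H^{2T}$.
\end{proof}

We also need derivatives of $\Phi$. Put $D_*:=\prod_iD(a+sMh_i)$. By \eqref{ode}, the matrices $\Omega_k^*:=D_*(\partial_k\cE)\cE^{-1}$ have entries in $\Z[a,s]$. Both $D_*$ and $\Omega^*_k$ have degree at most $Cm$ and length at most $H^{Cm}$. For a multi-index $\nu$, define $\Phi_\nu$ by
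\begin{equation}\label{derived}
D_*^{|\nu|}\,\partial^\nu(\Phi\,\cE)=\Phi_\nu\,\cE.
\end{equation}
Raising $\nu_k$ by $1$ replaces $\Phi_\nu$ with $D_*\partial_k\Phi_\nu-|\nu|(\partial_kD_*)\Phi_\nu+\Phi_\nu\Omega_k^*$. As long as $|\nu|\leq T/m$, each step adds at most $Cm$ to the degree and multiplies the length by at most $H^{Cm}$. In this range, $\Phi_\nu\in\Z[a,s]^R$ therefore has degree at most $CT$ and length at most $H^{CT}$. Moreover $\Phi_\nu$ satisfies \eqref{vanish}, since $\partial^\nu$ acts coefficientwise on $\cK[[s]]$.

\begin{lem}\label{zero}
Let $a$ be a centre, and let $\Xi:=\xi_1\otimes\dots\otimes\xi_m$. Then $\Phi_\nu(a,1)\,\Xi=0$ for all $|\nu|\leq T/m$.
\end{lem}

\begin{proof}
Fix $v\in\Sigma$, and let $\cE_v(s)$ be the specialization of $\cE$ at $(a,E_v)$. Write $\xi_i$ in the basis $E_v(a+Mh_i)t_{v,i}^{(k)}$, $1\leq k\leq r$. By \eqref{defA} and Lemma~\ref{taylor} applied to the entries of $E^{-1}$, its first coordinate is at most $H^CX_v$ and the others are at most $H^CX_vH^{-\lambda_v}$. Hence $\Xi=\sum_Iy_I\,\cE_v(1)t_{v,I}$, where
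$$|y_I|_v\leq H^{Cm}X_v^m\quad\text{for all }I,\qquad|y_I|_v\leq H^{Cm}X_v^mH^{-3m\lambda_v/5}\quad\text{if $I$ is not heavy}.$$

Let $\psi_I(s):=\Phi_\nu(a,s)\cE_v(s)t_{v,I}$. Give a power series $\sum b_js^j$ the submultiplicative norm $\sum|b_j|_v\,\rho^{j/2}$. Since $B\leq\rho^{1/2}/2$, Lemma~\ref{taylor} shows that the entries of $E_v(a+sMh_i)$ have norm at most $H^C$. As $T\geq m$, the series $\psi_I$ has norm at most $H^{CT}$. So $|\psi_I(1)|_v\leq H^{CT}$ for all $I$. If $I$ is heavy, \eqref{vanish} improves this to
$$|\psi_I(1)|_v\leq H^{CT}\rho^{-T'/2}=H^{CT-2mT}\leq H^{CT-3m\lambda_v/5}.$$
Summing over $I$, we get $|\Phi_\nu(a,1)\Xi|_v\leq H^{CT}X_v^mH^{-3m\lambda_v/5}$. By \eqref{window},
$$\prod_{v\in\Sigma}|\Phi_\nu(a,1)\Xi|_v\leq H^{CT+mT-27mT/25},$$
which is less than $1$ for $m$ large. For a nonzero integer, the product on the left is at least $1$.
\end{proof}

\subsection{The zero estimate}

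\begin{proof}[Proof of Proposition~\ref{cluster}]
We now set $s=1$ and work over $\CC$, on the complement $U'$ of the $m$ hypersurfaces $\Delta(a+Mh_i)=0$. Let $\cE_1(a)$ be a tensor product of local holomorphic branches of the $E(a+Mh_i)$. Identity \eqref{derived} holds for $\cE_1$, because it only depends on \eqref{ode}. Let $\phi_1,\dots,\phi_R$ be the entries of $\Phi(a,1)\cE_1(a)$.

We claim that the $\phi_l$ are linearly independent over $\CC$. Let $\Pi\subseteq\Gamma_0^m$ be the joint monodromy group of the $m$ factors over $U'$. It surjects onto each factor, so its intersection with the $i$-th factor is normal in $\Gamma_0$. The tuple being generic, a small loop around a general point of a component of the $i$-th hypersurface acts trivially on the other factors. Such loops normally generate the fundamental group of the complement of that hypersurface in $\CC^N$. Hence $\Pi=\Gamma_0^m$, and this group acts irreducibly on $(\CC^r)^{\otimes m}$. The space of linear relations among the $\phi_l$ is stable under $\Pi$. It is a proper subspace since $\Phi(a,1)\neq0$, so it is zero, as claimed.

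By the generalized Wronskian criterion \cite{BD}, there are multi-indices $\nu^1,\dots,\nu^R$ with $|\nu^k|<R$ such that $\det(\partial^{\nu^k}\phi_l)$ is not identically zero. We may assume that $A_0\geq2mR$. Let $W(a)$ be the determinant with rows $\Phi_{\nu^k}(a,1)$. It is a polynomial of degree at most $CRT$. For any choice of local branches, \eqref{derived} gives
$$W\cdot\det\cE_1=D_*(a,1)^{\sum|\nu^k|}\det(\partial^{\nu^k}\phi_l),$$
so $W\neq0$.

Let $a$ be a centre. Choose branches near $a$, and put $(y_l):=\cE_1(a)^{-1}\Xi\neq0$. By Lemma~\ref{zero} and \eqref{derived}, all derivatives of $\sum y_l\phi_l$ of order at most $T/m$ vanish at $a$. A column operation shows that $W$ vanishes at $a$ with multiplicity at least $T/m-R\geq T/(2m)$.

On a grid with $k$ points on each side, the multiplicities of a nonzero polynomial of degree $d$ in $N$ variables add up to at most $dk^{N-1}$ \cite{DKSS}. So a cube with $\lceil H\rceil$ integer points on each side contains $O(H^{N-1})$ centres. All centres lie in $O(H^{w-N})$ such cubes, and the result follows.
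\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
Given irreducible factors $P,Q$ of $\Delta$ over $\CC$, the $b\in\CC^N$ such that $P(a+b)$ is proportional to $Q(a)$ form a proper Zariski closed set. Indeed, the ratio is determined by the terms of top degree, and $P$ is not constant. Hence a proportion $O(1/B)$ of all tuples are not generic.

For $a\in\Z^N$, let $\chi(a)$ be the proportion of $h\in\llbracket1,B\rrbracket^N$ such that $a+Mh\in\cA$. This function is supported on $O(H^w)$ points, and $\sum_a\chi(a)=\#\cA$. Expanding the $m$-th power and using Proposition~\ref{cluster}, we find
$$\sum_a\chi(a)^m\ll H^{w-1}+H^w/B.$$
H\"older's inequality gives $\#\cA\ll H^wB^{-1/m}\ll H^w(\log H)^{-2}$, as required.
\end{proof}

\begin{cor}\label{largelifts}
For every $A\geq1$ there is $A_1\geq3$ such that only $o(H^w)$ good parameters carry an $\cS$-lift whose size lies in $[H^{A_1},\exp(H^A)]$.
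\end{cor}

\begin{proof}
Let $\xi$ be such a lift. Lemmas~\ref{taylor} and~\ref{approx} give $\|\xi\|_\infty\leq H^CY^{1/2}$. For each $v$, they also give an eigenbasis and a scalar $y_0$ with $\|\xi-y_0u\|_v\leq H^CY_{v,1}$.

In Family I, we use the frame of eigenbases and $\cT=\{(1,\dots,1)\}$. In Family II, we use the reduced frame, of rank $n-1\geq4$, with $\cT=\{0,\pm2\}^{n-1}\setminus\{0\}$, and we replace $\xi$ by $\pi_a\xi$. The vector $\pi_au$ lies on one of the lines defining $\dist_v$ (it may be zero), and the same bounds hold with a larger $C$. In both cases our integer vector is nonzero, because the $Z_j^2$ are distinct, and the frame is irreducible by Lemma~\ref{monodromy}.

Take $X:=H^CY^{1/2}$, $\varepsilon_\infty:=q^2/Y$ and $\varepsilon_\ell:=\min(1,H^C|q|_\ell^2)$. Then $\prod\varepsilon_v\leq H^{C\#\cS}/Y$. If $A_1$ is large, this is at most $X^{-19/10}$, and Theorem~\ref{large} applies.
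\end{proof}

\section{Solutions of polynomial size}\label{secmedium}

The Wronskian argument requires $T\geq2mR$, so it leaves out a polynomial range of sizes. We treat this range separately.

\begin{prop}\label{medium}
For every $A_1\geq3$, only $o(H^w)$ good parameters carry an $\cS$-lift whose size lies in $[H^3,H^{A_1}]$.
\end{prop}

There are $O((\log H)^{\#\Sigma})$ possibilities for $q$ and for a dyadic interval $[Y,2Y]$ containing the size, with $Y\geq H^3$. We fix one. In this Section, $B:=\lfloor H^\beta\rfloor$, where $\beta\in(0,\sigma)$ is a constant chosen below. The good parameters are covered by $O(H^w/B^N)$ sets of the form $a_0+M\llbracket-B,B\rrbracket^N$ with $a_0$ good, and we fix one of these too.

For each $h\in\llbracket-B,B\rrbracket^N$ such that $a_0+Mh$ is good and carries a lift of the kind considered, choose such a lift $\xi(h)$. At each $v$, the eigenbasis provided by Lemma~\ref{approx} is the continuation $E_v(a_0+Mh)$ of an eigenbasis $E_v$ at $a_0$. We split the values of $h$ into $O(1)$ classes according to $(E_v)_{v\in\Sigma}$, and let $\mathcal{H}$ be one class. It is enough to prove that $\#\mathcal{H}\ll B^{N-\gamma}$ for a constant $\gamma>0$.

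\begin{lem}\label{determinant}
There are constants $d$ and $\beta>0$ such that some nonzero row vector $\Psi\in\Q[h]^n$, of degree at most $d$, satisfies $\Psi(h)\xi(h)=0$ for all $h\in\mathcal{H}$.
\end{lem}

\begin{proof}
Let $P:=\binom{d+N}{N}$, and attach to $h\in\mathcal{H}$ the vector $\omega(h):=(h^\mu\xi(h))_{|\mu|\leq d}\in\Z^{nP}$. We must show that the determinant $\delta$ of any $nP$ of these vectors is zero.

Fix $v$. Let $K_v(h)$ be the matrix $K$ attached to $E_v(a_0+Mh)$, and write $K_v(h)^{-1}=\sum_\nu J_\nu h^\nu$. By Lemma~\ref{taylor}, $\|J_\nu\|_v\leq H^C\rho^{-|\nu|}$. Consider the linear map
$$(\omega_\mu)_{|\mu|\leq d}\longmapsto\Big(\sum_{|\nu|\leq d-|\mu|}J_\nu\,\omega_{\mu+\nu}\Big)_{|\mu|\leq d}.$$
It is block triangular, with determinant $\det K_v(0)^{-P}$. The block of index $\mu$ in the image of $\omega(h)$ is a truncation of the series for $h^\mu K_v(h)^{-1}\xi(h)$. We have $\|\xi(h)\|_v\leq H^C$ and $B\leq\rho/2$. So by Lemma~\ref{approx}, the entry of index $i$ in this block is
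$$\ll_d B^{d+1}\big(Y_{v,i}+H^C\rho^{|\mu|-d}\big),$$
where $C$ does not depend on $d$.

Since $Y_{v,i}\geq H^{-C}$, there is a constant $d_0$, independent of $d$, such that the first term dominates when $|\mu|\leq d-d_0$. There are at most $d_0NP/d$ other indices $\mu$, and for them the bracket is at most $H^CY_{v,i}$. Therefore
$$|\delta|_v\ll_d\Big(B^{n(d+1)}H^{C/d}\,|\det K_v(0)|_v\prod_{i=0}^{n-1}Y_{v,i}\Big)^P.$$
By \eqref{detK} and \eqref{prodY}, and because $Y\geq H^3$ and $n\geq5$,
$$\prod_{v\in\Sigma}\Big(|\det K_v(0)|_v\prod_iY_{v,i}\Big)\ll H^{n(n-1)}Y^{-n(n-2)/2}\leq H^{-n(n-4)/2}\leq H^{-2}.$$
Choosing $d$ large and then $\beta$ small, we obtain $\prod_{v\in\Sigma}|\delta|_v\ll H^{-P}$. Hence the integer $\delta$ is zero.
\end{proof}

We shall use the following theorem of Heath-Brown \cite[Theorem~15]{HB}. Let $F\in\Z[x_1,x_2]$ be absolutely irreducible, let $B_1,B_2\geq2$, and let $Q$ be the maximum of $B_1^iB_2^j$ over the monomials $x_1^ix_2^j$ occurring in $F$. Then the number of integer zeros of $F$ with $|x_1|\leq B_1$ and $|x_2|\leq B_2$ is
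\begin{equation}\label{HB}
\ll_{\deg F,\,\varepsilon}Q^\varepsilon\exp\left(\frac{\log B_1\log B_2}{\log Q}\right).
\end{equation}

\begin{lem}\label{hilbert}
Let $F\in\Z[h_1,\dots,h_N,z]$ be nonzero of degree at most $d'$, and let $\tau\geq1$. There are at most $d'$ polynomials $\phi\in\CC[h]$, of degree at most $d'$, with the following property. For all but $O(B^{N-1/(2\tau+2)})$ values of $h\in\llbracket-B,B\rrbracket^N$, every integer root of $F(h,z)$ with $|z|\leq B^\tau$ is one of the $\phi(h)$. The implied constant depends only on $N$, $d'$ and $\tau$.
\end{lem}

\begin{proof}
A nonzero polynomial in $h$ of bounded degree has $O(B^{N-1})$ zeros in the box. So we may assume that $F$ is irreducible over $\Q$ and involves $z$. Let $\zeta$ be a root of $F$ in an algebraic closure of $\Q(h)$. If the $(d'+1)$-th derivative of $\zeta$ with respect to each $h_k$ vanishes, then every local holomorphic root of $F$ is a polynomial. In that case $F$ is a constant times a product of factors $z-\phi(h)$, and we are done.

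Otherwise, assume that this derivative is nonzero for $k=1$. By implicit differentiation it equals $F^*(h,\zeta)/F_z(h,\zeta)^{2d'+1}$, where $F^*$ has bounded degree. The resultant of $F$ and $F^*F_z$ with respect to $z$ is nonzero, and we discard its zeros.

Fix $h_2,\dots,h_N$. Each remaining solution is a zero of a $\Q$-irreducible factor $F_1(h_1,z)$ of the specialization of $F$. As $F_z\neq0$ at this solution, $F_1$ involves $z$. As $F^*\neq0$ there, $F_1$ is not proportional to $z-\phi(h_1)$ for a polynomial $\phi$. So $F_1$ has a monomial divisible by $z^2$ or by $h_1z$. If $F_1$ is not absolutely irreducible, it has $O(1)$ rational zeros. If it is, \eqref{HB} applies with $B^{\tau+1}\leq Q\leq B^{\tau d'}$ and gives $O(B^{1-1/(2\tau+2)})$ zeros. It remains to sum over $h_2,\dots,h_N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{medium}]
Take $\Psi$ as in Lemma~\ref{determinant}, and discard the $O(B^{N-1})$ values of $h$ with $\Psi(h)=0$. The other pairs $(h,\xi(h))$ belong to the constructible set
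$$\big\{(h,\xi)\ \big|\ \Psi(h)\neq0,\ \ \Psi(h)\xi=0,\ \ (a_0+Mh,\xi/q)\in\cD\big\}.$$
Its fibres over $h$ are finite, since each $\cD_a$ is an irreducible curve spanning $\CC^n$. It is defined over $\Q$, and it varies in a fixed algebraic family, with parameters $a_0$, $M$, $q$ and the coefficients of $\Psi$. So for each coordinate $\xi_k$, there is a nonzero integer polynomial $F_k(h,\xi_k)$ of bounded degree vanishing on this set.

We have $\|\xi(h)\|_\infty\leq H^C\leq B^\tau$ for a constant $\tau$. Apply Lemma~\ref{hilbert} to each $F_k$. Apart from $O(B^{N-1/(2\tau+2)})$ values of $h$, we get $\xi(h)=\phi(h)$ for one of $O(1)$ polynomial maps $\phi\colon\CC^N\to\CC^n$ of bounded degree. Fix finitely many polynomial equations for $\cD$. By Lemma~\ref{nosection}, for each $\phi$ one of them does not vanish identically on $(a_0+Mh,\phi(h)/q)$. So each $\phi$ accounts for $O(B^{N-1})$ elements of $\mathcal{H}$. Thus $\#\mathcal{H}\ll B^{N-1/(2\tau+2)}$, as required.
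\end{proof}

\section{Density of curves with an $\cS$-integral point}\label{secend}

The smallest points can be counted directly.

\begin{lem}\label{small}
Only $o(H^w)$ polynomials $f\in\cP(H)$ give a curve with an $\cS$-integral point whose abscissa has size $Y\leq H^3$.
\end{lem}

\begin{proof}
Fix $c_2,\dots,c_{n-1}$, $p$ and $q$. We count the $c_n\in[-H^n,H^n]$ such that $q^{2n}f(p/q^2)=b^2$ with $b\geq0$. The integer $b$ determines $c_n$. Its square is fixed modulo $q^{2n}$ and is prime to $q$. Since $q$ has at most $\#\cS$ prime factors, $b$ lies in $O(1)$ classes modulo $q^{2n}$.

Moreover $b^2$ lies in an interval of length $2q^{2n}H^n$, so $b$ lies in an interval of length $O(q^nH^{n/2})$. If $|p|\geq4Hq^2$, then $b\gg|p|^{n/2}$, and this length improves to $O(q^{2n}H^n|p|^{-n/2})$. In both cases there are $O(1+H^nY^{-n/2})$ values of $c_n$. We have $Y\geq\max(|p|,H)$, so summing over $p$ and $q$ gives
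$$O\big((\log H)^{\#\cS}(H^3+H^{n/2+1})\big)=o(H^n).$$
There are $O(H^{w-n})$ choices for $c_2,\dots,c_{n-1}$.
\end{proof}

At the other end, we use the form of Baker's theorem due to B\'erczes, Evertse and Gy\H{o}ry \cite[Theorem~2.2]{BEG}. For a separable $f\in\Z[x]$ of degree $n\geq3$, it bounds the logarithmic height of every $\cS$-integral solution of $y^2=f(x)$ by $C_1\|f\|_\infty^{C_2}$, where $C_1,C_2$ depend only on $n$ and $\cS$. Hence there is $A=A(g,\cS)$ such that, for large $H$ and $f\in\cP(H)$, the abscissa of every $\cS$-integral point has size
\begin{equation}\label{baker}
Y\leq\exp(H^A).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\varepsilon>0$. The zero set of the discriminant has measure $0$ over $\R$ and over each $\Z_\ell$, and almost all $f$ are irreducible by Hilbert's Irreducibility Theorem. So for $\kappa$ small and $H$ large, all but at most $\varepsilon H^w$ of the $f\in\cP(H)$ are irreducible and satisfy the two conditions on the discriminant in Definition~\ref{good}. We take $\kappa$ small enough for Corollary~\ref{tight} as well, and discard the characteristic polynomials of the exceptional orbits. At most $2\varepsilon H^w$ polynomials have been removed.

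Let $f$ be a remaining polynomial whose curve has an $\cS$-integral point. By Proposition~\ref{lift}, its abscissa has an $\cS$-lift $\xi$ at some $a$ with $f_a=f$. In Family II, the parameter $a$ is good. In Family I, it becomes good after replacing $(\Theta_a,\xi)$ by $(\gamma\Theta_a\gamma^{-1},\gamma\xi)$ for a suitable $\gamma\in G(\Z)$. In each family, $a$ determines $f$.

Take $A$ as in \eqref{baker}, and $A_1$ as in Corollary~\ref{largelifts} for both families. The size of the lift is at most $H^3$, or lies in $[H^3,H^{A_1}]$, or lies in $[H^{A_1},\exp(H^A)]$. By Lemma~\ref{small}, Proposition~\ref{medium} and Corollary~\ref{largelifts} respectively, each case occurs for $o(H^w)$ polynomials. The total count is thus at most $(2\varepsilon+o(1))H^w$, and $\varepsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hasse}]
As $f$ is monic of odd degree, $y^2=f(x)$ has real solutions, and its reduction modulo every odd prime is absolutely irreducible. By the Lang--Weil estimate and Hensel's lemma, it is soluble in $\Z_\ell$ for all $\ell$ greater than a constant $\ell_0(g)$. If $c_n\equiv1\pmod{8\prod_{\ell\leq\ell_0}\ell}$, then $x=0$ gives a solution in the remaining $\Z_\ell$. So the locally soluble equations have positive lower density, and we conclude by Theorem~\ref{main} with $\cS=\emptyset$.
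\end{proof}

\end{document}
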